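\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\proof}[1]{\par\smallskip\noindent{\bf Proof#1.}\ }
\newcommand{\qed}{\penalty 500\hfill$\square$\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}\ }

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\newtheorem{cor}[lem]{Corollary}

\title{Blow-up for the wave equation with a general nonlinearity:
stability, rate and regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that ODE blow-up for $u_{tt}-\Delta u=f(u)$ is stable, and takes place
on a smooth spacelike hypersurface, in every dimension and for every smooth $f$
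that is nonnegative at infinity and satisfies the Keller--Osserman condition. In
dimension one, if $f$ is nondecreasing at infinity, every blow-up solution that is
bounded from below blows up at the ODE rate along a spacelike curve. For smooth
$f$ and smooth data, this curve is smooth if $f(u)\ge u^{1+\eps}$ at infinity. It
can have a corner if $f(u)=u\log^\lambda(2+u^2)$, $\lambda>2$.
\end{abstract}

\section{Introduction}
Let $N\ge1$ and $f\in C^1(\R)$. This paper deals with the Cauchy problem
\begin{equation}\label{main}
\left\{
\begin{aligned}
u_{tt}-\Delta u&=f(u),&&x\in\R^N,\ t>0,\\
(u,u_t)&=(u_0,u_1),&&x\in\R^N,\ t=0.
\end{aligned}
\right.
\end{equation}
Two hypotheses are in force throughout: for some $a\in\R$,
\begin{equation}\label{pos}
f(a)>0\quad\text{and}\quad f\ge0\ \text{ on }[a,+\infty),
\end{equation}
and the Keller--Osserman condition holds, namely
\begin{equation}\label{KO}
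\int^{+\infty}\frac{du}{\sqrt{F(u)}}<+\infty,\qquad F(u):=\int_a^uf .
\end{equation}
The role of \eqref{KO} in the blow-up of waves goes back to J.B. Keller
\cite{keller}. For $u>a$, put
$$
V(u)=\sqrt{2F(u)},\qquad \psi(u)=\int_u^{+\infty}\frac{du'}{V(u')},\qquad
G(u)=\int_a^uV(u')\,du'.
$$
The relation $\psi(u)=T-t$ defines a solution of the ODE $u''=f(u)$ that blows up
at time $T$. A solution of \eqref{main} that is not global lives on a maximal
domain $D=\{0\le t<T(x)\}$, where $T$ is $1$-Lipschitz (see \cite{alinhac}). A
point $x_0$ is \emph{non-characteristic} if $T(x)\ge T(x_0)-\theta|x-x_0|$ near
$x_0$, for some $\theta<1$.

Does the ODE govern the blow-up of $u$, and how regular is $T$? For power-type
nonlinearities, L. Caffarelli and A. Friedman \cite{cf1,cf2} obtained a $C^1$
spacelike blow-up surface when $N\le3$, under conditions on the data. F. Merle and
H. Zaag \cite{mz1,mz2,mz3} treated all data for $N=1$ and $f(u)=|u|^{p-1}u$. The
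case $N=1$, $f(u)=e^u$ is studied in \cite{godin,amz}. These equations are scale
invariant. M.A. Hamza and H. Zaag \cite{hz} showed that this invariance is not
indispensable, by finding the blow-up rate for a power multiplied by a logarithm
(see also \cite{hz2}). T. Roy and H. Zaag \cite{rz} formulate the general
question: is the rate near non-characteristic points given by the ODE for other
nonlinearities? They answer it for a power multiplied by an iterated logarithm.

We approach this question with no model nonlinearity in the background. The idea
comes from the work of O. Costin and L. Dupaigne \cite{cd} on the elliptic problem
$\Delta u=f(u)$ in a ball, with $u=+\infty$ on the boundary. For radial solutions,
they take $u$ as the independent variable and the energy defect
$g=F(u)-\frac12u_r^2$ as the unknown. Then $f$ drops out of the equations, and
\eqref{KO} alone gives $g\sim(N-1)G=o(F)$. We show that this device applies to
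\eqref{main} without any symmetry, and that it gives estimates of all orders with
constants independent of $f$.

Wherever $u>a$ and $u_t>|\nabla u|$, define $U=(P,Z)$ by
\begin{equation}\label{PZ}
P=-\frac{\nabla u}{u_t},\qquad Z=\frac{u_t^2-|\nabla u|^2}{2F(u)}-1 .
\end{equation}
Thus $U$ takes its values in $\cO=\{|P|<1,\ Z>-1\}$. We say that a smooth solution
\emph{blows up regularly} if, for some $M>a$, there is a smooth function $h$ on
$\R^N\times[M,+\infty)$ such that $u(x,h(x,m))=m$, $h_m>0$, and
\begin{itemize}
\item $h(\cdot,M)$ lies between two positive constants, and every derivative of
$u$ (including $u$) is bounded on $\{0\le t\le h(x,M)\}$;
\item as a function of $(x,m)$, $U$ stays in a compact subset of $\cO$, and each
of its $x$-derivatives is bounded on $\R^N\times[M,+\infty)$.
\end{itemize}
In that case $T=\lim_{m\to+\infty}h(\cdot,m)$. Our first theorem holds in every
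dimension, with no condition on $f$ other than \eqref{pos}, \eqref{KO} and
smoothness.

\begin{thm}\label{thm stab}
Let $N\ge1$ and let $f\in C^\infty(\R)$ satisfy \eqref{pos} and \eqref{KO}.
\begin{enumerate}
\item[(i)] The data in $C_b^\infty\times C_b^\infty$ that lead to regular blow-up
form an open set for the norm of $C^{N+4}\times C^{N+3}$. On this set, $T$ depends
continuously on the data, in the $C^1$ norm.
\item[(ii)] This set contains the data of every solution of $u''=f(u)$ that tends
to $+\infty$ in finite time. Given $\chi\in C^\infty_b$ with $\inf\chi>0$, it also
contains $(M,V(M)\chi)$ for all large constants $M$.
\item[(iii)] If $u$ blows up regularly, then $T\in C_b^\infty$ and
$\sup|\nabla T|<1$. As $t\uparrow T(x)$, uniformly in $x$,
\begin{equation}\label{profile}
\psi(u(x,t))=(1+o(1))\,\frac{T(x)-t}{\sqrt{1-|\nabla T(x)|^2}}
\end{equation}
and
\begin{equation}\label{curv}
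F(u)-\frac{u_t^2-|\nabla u|^2}2=
\left(\dv\frac{\nabla T}{\sqrt{1-|\nabla T|^2}}+o(1)\right)G(u).
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}\rm
The stability of ODE blow-up was known for $e^u$, by S. Kichenassamy \cite{kich},
and for pure powers; see \cite{ds,mz4}, M. Ostermann \cite{ost} for all dimensions
and powers, and I. Kadar and W. Li \cite{kl} for general spacelike blow-up surfaces
and their regularity. Several of these works require fewer derivatives than we do.
Theorem \ref{thm stab} allows $f$ to grow arbitrarily fast, to be barely
superlinear, or to oscillate: $\exp(e^u)$, $u\log^3(2+u^2)$ and $u^2(1+\sin u)$ are
all admissible.
\end{rem}

In dimension one we can treat arbitrary data. We assume that
\begin{equation}\label{weakmon}
F(u)\le Cuf(u)\qquad\text{for all large $u$,}
\end{equation}
which is true whenever $f$ is nondecreasing at infinity.

\begin{thm}\label{thm rate}
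Let $N=1$ and let $f\in C^1(\R)$ satisfy \eqref{pos}, \eqref{KO} and
\eqref{weakmon}. Let $u$ be a non-global solution with data in
$C^2(\R)\times C^1(\R)$. Let $x_0$ be a point such that $u$ is bounded from below in
the cone
$$K(x_0)=\{0\le t<T(x_0)-|x-x_0|\}.$$
Then $x_0$ is non-characteristic, and $u$ blows up at the ODE rate. More precisely,
$T$ has Lipschitz constant less than $1$ near $x_0$, and there is $\Lambda\ge1$ such
that
\begin{equation}\label{rate}
\Lambda^{-1}(T(x)-t)\le\psi(u(x,t))\le\Lambda(T(x)-t)
\end{equation}
for all $(x,t)\in D$ close to $(x_0,T(x_0))$.
\end{thm}

A very mild superlinearity condition makes the blow-up curve regular.

\begin{thm}\label{thm reg}
In the setting of Theorem \ref{thm rate}, suppose that there are $\eps>0$ and a
sequence $m_j\to+\infty$ such that
\begin{equation}\label{super}
\psi(m_j)\le m_j^{-\eps}.
\end{equation}
Then, near $x_0$, $T$ is $C^{1,1}$ and \eqref{profile} holds. If $f,u_0,u_1$ are
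$C^\infty$, then, near $x_0$, $T$ is $C^\infty$ and \eqref{curv} holds.
\end{thm}

\begin{cor}\label{cor}
Let $N=1$. Let $f\in C^\infty(\R)$ be nondecreasing at infinity, with
$f(u)\ge u^{1+\eps}$ for some $\eps>0$ and all large $u$. Let the data be smooth.
Suppose either that $f$ is bounded from below, or that $u_0,u_1\ge0$ and $f\ge0$ on
$[0,+\infty)$. Then either $u$ is global, or it blows up on a $C^\infty$ spacelike
curve, and \eqref{profile}, \eqref{curv} hold locally uniformly.
\end{cor}
\proof{} We have $\psi(u)\le Cu^{-\eps/2}$ for large $u$, which gives \eqref{KO} and
\eqref{super}. In the first case, d'Alembert's formula bounds $u$ from below in
every cone. In the second case, it shows that the solution with nonlinearity
$f(\max(u,0))$ is nonnegative, so $u\ge0$ by uniqueness. Theorems \ref{thm rate}
and \ref{thm reg} thus apply at every point.\qed

One might expect \eqref{super} to be a technical restriction. In fact, the
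differentiability theorem of Caffarelli and Friedman is false for slowly growing
nonlinearities.

\begin{thm}\label{thm corner}
Let $N=1$ and let $f\in C^\infty(\R)$ satisfy \eqref{pos}, \eqref{KO} and
\begin{equation}\label{slow}
\int^{+\infty}\frac{G}{F^{3/2}\,\psi^2}\,du<+\infty .
\end{equation}
Then there are smooth, compactly supported data for which
\begin{equation}\label{corner}
\tfrac14|x|\le T(0)-T(x)\le\tfrac12|x|\qquad\text{for $x$ near $0$.}
\end{equation}
This applies to $f(u)=u\log^\lambda(2+u^2)$ for every $\lambda>2$.
\end{thm}

\begin{rem}\rm
The corner in \eqref{corner} is non-characteristic, and $u\to+\infty$ there. It is
thus different from the corners found for powers in \cite{mz3}, which have slopes
$\pm1$ and are caused by changes of sign.
\end{rem}

\begin{rem}\rm
For powers, the absence of characteristic points for nonnegative solutions is
proved in \cite{mz3}. Unlike \cite{mz1,mz2,mz3,hz,rz}, Theorems \ref{thm rate} and
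\ref{thm reg} say nothing about cones in which $u$ is unbounded both from above and
from below. We also leave open the case of arbitrary data when $N\ge2$, and the
regularity of $T$ when \eqref{super} and \eqref{slow} both fail.
\end{rem}

\medskip
\noindent{\bf Outline of the paper}
\begin{enumerate}
\item Section \ref{sec time} rewrites \eqref{main} as a first order system in which
$f$ appears only through a damping coefficient.
\item In Section \ref{sec stab}, we check that the damping has a good sign at every
order of differentiation. Theorem \ref{thm stab} follows.
\item In Section \ref{sec rate}, we obtain Theorem \ref{thm rate} from a maximum
principle along characteristics.
\item Theorem \ref{thm reg} is proved in Section \ref{sec reg}, by showing that the
variation of the slope of the level curves escapes from any backward light cone.
\item In Section \ref{sec corner}, we see that for slowly growing $f$ this slope can
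form a shock instead, and we prove Theorem \ref{thm corner}.
\end{enumerate}

\noindent{\bf Notation}

\noindent The value of the constant $C$ may change from line to line. $C_b^\infty$ is
the space of smooth functions on $\R^N$ that are bounded together with each of their
derivatives, and $C^k$ norms are taken over $\R^N$. We write $f,F,V$ for
$f(u),F(u),V(u)$. From Section \ref{sec rate} on, $p$ and $q$ denote derivatives of
$u$, not exponents.

\section{The solution as time variable}\label{sec time}
Consider a $C^2$ function $u$ with $u>a$ and $u_t>|\nabla u|$. Its level sets are
spacelike graphs $t=h(x,u)$. We perform the classical hodograph transformation, that
is, we use $(x,u)$ as independent variables. Except in the expression $\nabla u$, the
operators $\nabla$ and $\dv$ now act at fixed $u$. With $v=u_t$, we have $h_u=1/v$
and $\nabla h=P$. The old derivatives in $t$ and $x_j$ become $v\partial_u$ and
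$\partial_j-vP_j\partial_u$. Since $\nabla u=-vP$, the wave operator applied to $u$
equals
$$
vv_u+\dv(vP)-vP\cdot(vP)_u=\partial_u\Big(\frac{v^2(1-|P|^2)}2\Big)+\dv(vP).
$$
Introduce the energy defect
$$g=F-\tfrac12(u_t^2-|\nabla u|^2)=-FZ.$$
The wave equation is then equivalent to
\begin{equation}\label{geq}
g_u=\dv(vP).
\end{equation}
This is the counterpart of the equation $g_u=(N-1)v/r$ of \cite{cd}. Next, set
$$
\sigma=-\psi(u),\qquad \rho=\sqrt{1+Z},\qquad\gamma=(1-|P|^2)^{-1/2},\qquad
b(\sigma)=\frac fV\ge0 .
$$
Then $v=V\rho\gamma$, $\partial_\sigma=V\partial_u$ and $F_\sigma=2bF$. Blow-up
corresponds to $\sigma\uparrow0$. In the variables $(x,\sigma)$,
\begin{equation}\label{cons}
h_\sigma=\frac1{\rho\gamma},\qquad P_\sigma=\nabla\frac1{\rho\gamma},\qquad
(FZ)_\sigma=-2F\dv(\rho\gamma P).
\end{equation}
As $P$ is a gradient, it follows that
\begin{equation}\label{sys}
\left\{
\begin{aligned}
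P_\sigma+\frac\gamma\rho(P\cdot\nabla)P+\frac{\nabla Z}{2\rho^3\gamma}&=0,\\
Z_\sigma+2\dv(\rho\gamma P)&=-2bZ.
\end{aligned}
\right.
\end{equation}

Conversely, let $U$ be a smooth solution of \eqref{sys} on
$\R^N\times[\sigma_0,\sigma_1]$, with values in a compact subset of $\cO$, bounded
derivatives, and $P(\cdot,\sigma_0)=\nabla h_0$. Put $X=\gamma P/\rho$ and
$\omega_{ji}=\partial_jP_i-\partial_iP_j$. The first equation reads
$$\partial_\sigma P_i+\sum_jX_j\omega_{ji}=\partial_i\frac1{\rho\gamma}.$$
Taking the curl gives $|\omega_\sigma+X\cdot\nabla\omega|\le C|\omega|$, so
$\omega\equiv0$. Hence $h=h_0+\int_{\sigma_0}^\sigma(\rho\gamma)^{-1}$ satisfies
$\nabla h=P$ and \eqref{cons}. The formula $u(x,h(x,\sigma))=\psi^{-1}(-\sigma)$
then defines a solution of the wave equation, for which \eqref{PZ} holds.

The asymptotics of $u$ can be read off from bounds on $U$.

\begin{lem}\label{lem asym}
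Let $B$ be a ball or $\R^N$. Let $(h,U)$ be associated with a $C^2$ solution $u$, on
$B\times[\sigma_0,0)$. Suppose that $U$ stays in a compact subset of $\cO$ and that
$\nabla U$ is bounded. Then $T=\lim_{\sigma\uparrow0}h$ is $C^{1,1}$,
$\sup|\nabla T|<1$, and \eqref{profile} holds uniformly in $B$. If every $\nabla^kU$
is bounded, then so is every $\nabla^kT$, $k\ge1$, and \eqref{curv} holds uniformly
in $B$.
\end{lem}
\proof{} By \eqref{cons}, $h_\sigma$, $P_\sigma$ and $\nabla P$ are bounded. So $h$
and $P$ converge uniformly as $\sigma\uparrow0$, and the limit $\nabla T$ of $P$ is
Lipschitz. Let $\psi(M)=-\sigma_0$. By \eqref{geq},
\begin{equation}\label{gint}
g(x,u)=g(x,M)+\int_M^uV\dv(\rho\gamma P)\,du',
\end{equation}
so $|g|\le C(1+G)$. As observed in \cite{cd}, $G=o(F)$: indeed, $F$ is nondecreasing
and unbounded, and $G(u)\le G(M')+2F(u)\psi(M')$ for $u\ge M'>a$. Thus $Z=-g/F\to0$
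uniformly. Now \eqref{profile} follows from $T-h=\int_\sigma^0(\rho\gamma)^{-1}$.

If every $\nabla^kU$ is bounded, then so is every $\nabla^kP_\sigma$, and
$\nabla^kP\to\nabla^{k+1}T$ uniformly. Differentiating \eqref{gint} in $x$ shows that
$\nabla Z\to0$ uniformly. So $\dv(\rho\gamma P)$ converges uniformly to the
divergence in \eqref{curv}. Since $G\to+\infty$, \eqref{gint} gives
\eqref{curv}.\qed

\section{Stability}\label{sec stab}
Here $f$ is smooth. Let $\Pi=I+\gamma^2P\otimes P$. Since
$\dv(\gamma P)=\gamma\sum_j\Pi e_j\cdot\partial_jP$, the system \eqref{sys} takes the
form $U_\sigma+\sum_jA_j(U)\partial_jU=(0,-2bZ)$, where
$$
A_j=\frac{\gamma P_j}\rho\,I+
\begin{pmatrix}0&\dfrac{e_j}{2\rho^3\gamma}\\[2mm]
2\rho\gamma\,(\Pi e_j)^{\mathsf T}&0\end{pmatrix}.
\qquad\text{Set}\qquad
S=\begin{pmatrix}\gamma^2\Pi&0\\0&\dfrac1{4\rho^4}\end{pmatrix}.
$$
The matrix $S$ is positive definite and each $SA_j$ is symmetric. We use the local
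theory of symmetric hyperbolic systems, in uniformly local Sobolev spaces (see
\cite{kato} and \cite[Chapter 2]{majda}), in the following form. Data in $C_b^\infty$
at $\sigma_0<0$, with values in a compact subset of $\cO$, generate a unique local
solution, all of whose derivatives are bounded. This solution can be continued past
any $\sigma_1<0$ up to which $U$ stays in a compact subset of $\cO$ and $\nabla U$
stays bounded.

The coefficient $b$ is not integrable at $\sigma=0$, and we have no upper bound for
it. The next lemma shows that none is needed. It belongs to the same circle of ideas
as the uniform estimates for stiff relaxation systems in \cite{yong}.

\begin{lem}\label{lem energy}
Let $\cK=\{|P|\le\theta,\ z_-\le Z\le z_+\}\subset\cO$. There are constants $c,C_0$
depending only on $N,\cK$ and, for $k\ge1$ and $R,\varrho>0$, a constant
$C_1=C_1(N,\cK,k,R,\varrho)$, with the following property. Let
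$c(\sigma_1-\sigma_0)\le\varrho$, and let $U$ be a smooth solution of \eqref{sys} on
$$\{\sigma_0\le\sigma\le\sigma_1,\ |x-x_0|\le2\varrho-c(\sigma-\sigma_0)\}$$
such that $U\in\cK$ and $|\nabla U|\le R$. Then
$$
\|U(\sigma_1)\|_{H^k(B_\varrho(x_0))}\le
C_0e^{C_1(\sigma_1-\sigma_0)}\|U(\sigma_0)\|_{H^k(B_{2\varrho}(x_0))}.
$$
None of these constants depends on $f$.
\end{lem}
\proof{} Let $Y=(Y_P,Y_Z)=\partial_x^\mu U$, with $|\mu|\le k$. The damping is linear
and its coefficient does not depend on $x$, so
$$Y_\sigma+\sum_jA_j\partial_jY=(0,-2bY_Z)+E_\mu,$$
where $E_\mu=\sum_j[A_j(U),\partial_x^\mu]\partial_jU$. The slices of the cone are
balls with radius in $[\varrho,2\varrho]$. On each of them, Moser's inequalities give
$\|E_\mu\|_{L^2}\le C\|U\|_{H^k}$, with $C=C(N,\cK,k,R,\varrho)$. By symmetry,
\begin{multline*}
\partial_\sigma(SY\cdot Y)+\sum_j\partial_j(SA_jY\cdot Y)\\
=\Big(S_\sigma+\sum_j\partial_j(SA_j)\Big)Y\cdot Y+2SY\cdot E_\mu
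-\frac b{\rho^4}Y_Z^2 .
\end{multline*}
The coefficient $b$ also enters $S_\sigma$, through the term $-2bZ$ in $Z_\sigma$.
Only the last diagonal entry of $S$ depends on $Z$, and its derivative with respect
to $Z$ is $-1/(2\rho^6)$. Hence the terms containing $b$ add up to
$$
b\Big(\frac Z{\rho^6}-\frac1{\rho^4}\Big)Y_Z^2=-\frac b{\rho^6}Y_Z^2\le0 .
$$
The other terms are bounded by $C(|Y|^2+|E_\mu|^2)$. Choose $c$ so that
$|\sum_jn_jSA_jY\cdot Y|\le c\,SY\cdot Y$ on $\cK$ for all unit vectors $n$. Then the
lateral boundary term has a good sign. It remains to integrate over the slices, sum
over $\mu$, and apply Gronwall's lemma.\qed

From now on, $s=\lfloor N/2\rfloor+2$.

\begin{pro}\label{pro life}
Let $\cK_0\subset\cO$ be compact and let $R_0>0$. There are $\eps_0,C_2>0$, depending
only on $N,\cK_0,R_0$, with the following property. Let $\sigma_0=-\psi(M)\ge-\eps_0$,
and let $U_0=(\nabla h_0,Z_0)\in C_b^\infty$ have values in $\cK_0$ and satisfy
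$\|U_0\|_{C^s}\le R_0$. Then the solution of \eqref{sys} with $U(\sigma_0)=U_0$ exists
on $\R^N\times[\sigma_0,0)$. It stays in a compact subset of $\cO$, every $\nabla^kU$
is bounded, and $|h_\sigma|+|P_\sigma|\le C_2$.
\end{pro}
\proof{} Take $\cK$ as in Lemma \ref{lem energy}, with $z_-<0<z_+$ and with $\cK_0$ in
its interior. Choose $C_S$ such that
$\|\nabla U\|_{L^\infty(B_1)}\le C_S\|U\|_{H^s(B_1)}$ and
$\|U\|_{H^s(B_2)}\le C_S\|U\|_{C^s}$. Put $R=4C_0C_S^2R_0$.

Suppose that $U\in\cK$ and $|\nabla U|\le R$ up to some $\sigma<0$. If $\eps_0$ is small,
Lemma \ref{lem energy} with $k=s$ and $\varrho=1$ improves the second bound to
$|\nabla U|\le R/2$. Since $F$ is nondecreasing, \eqref{cons} gives
$$
|P-\nabla h_0|+\Big|Z-\frac{F(M)}{F}Z_0\Big|\le C(N,\cK)R\,\eps_0 .
$$
The number $F(M)Z_0/F$ lies between $0$ and $Z_0$. So, for small $\eps_0$, $U$ remains in
a fixed compact subset of the interior of $\cK$. By continuity and the continuation
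criterion, $U$ exists and satisfies both bounds on $[\sigma_0,0)$. Lemma
\ref{lem energy}, now with arbitrary $k$, bounds the higher derivatives. The last
estimate follows from \eqref{cons}.\qed

\proof{ of Theorem \ref{thm stab}} Part (iii) is contained in Lemma \ref{lem asym}. Note
also that \eqref{sys} bounds all derivatives of $U$ when $\sigma$ stays away from $0$. In
particular, $M$ may be increased in the definition of regular blow-up.

For (ii), a solution of the ODE tending to $+\infty$ eventually satisfies $u'>0$ and
$(u')^2=2F(u)+\text{const}$. So $P=0$ and $Z\to0$. The data $(M,V(M)\chi)$ correspond to
$h_0=0$ and $U_0=(0,\chi^2-1)$, which do not depend on $M$. Proposition \ref{pro life}
applies as soon as $\psi(M)$ is small.

To prove (i), let $u$ blow up regularly. Let $\cK_0\subset\cO$ be a compact neighborhood
of the closure of the range of $U$, and let $R_0=1+\sup_{m\ge M}\|U(\cdot,m)\|_{C^s}$. Fix
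$M_1\ge M+1$ with $\psi(M_1)\le\eps_0(N,\cK_0,R_0)$. Set
$\Omega_i=\{0\le t\le h(x,M_1+i)\}$ for $i=1,2$. The derivatives of $u$ are bounded on
$\Omega_2$. Moreover, $\Omega_1$ is covered by truncated backward light cones contained in
$\Omega_2$, whose slices have radii between two positive constants.

Let $\tilde u$ have data in $C_b^\infty$, at a small distance $\eps$ from those of $u$ in
$C^{N+4}\times C^{N+3}$. Apply the usual energy estimates for the semilinear wave equation
to $\tilde u-u$ on these cones. They show that $\tilde u$ exists on $\Omega_1$, has bounded
derivatives of all orders there, and satisfies
$$\|\tilde u-u\|_{C^{s+1}(\Omega_1)}\le C\eps,$$
because $H^{N+4}$ embeds into $C^{s+1}$. Between the levels $M_1-1$ and $M_1+1$, $u_t$ is
bounded below by a positive constant. By the implicit function theorem, $\tilde u=M_1$ on
a graph $t=\tilde h_0(x)$. As $\eps\to0$, $\tilde h_0\to h(\cdot,M_1)$ in $C^{s+1}$, and the
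value $\tilde U_0$ of \eqref{PZ} on this graph tends to $U(\cdot,M_1)$ in $C^s$.

For small $\eps$, Proposition \ref{pro life} therefore applies to $\tilde U_0$. It produces
a solution of the wave equation above the spacelike graph of $\tilde h_0$, with the same
Cauchy data as $\tilde u$. By uniqueness, this solution continues $\tilde u$. So $\tilde u$
blows up regularly. Finally, the bound on $h_\sigma$ and $P_\sigma$ gives
$$\limsup_{\eps\to0}\|\tilde T-T\|_{C^1}\le 2C_2\psi(M_1),$$
and $M_1$ can be taken arbitrarily large.\qed

\section{The blow-up rate in dimension one}\label{sec rate}
Let $N=1$. Up to a translation, set $\xi=(t+x)/2$ and $\eta=(t-x)/2$. We think of the
$\xi$-axis as horizontal and the $\eta$-axis as vertical. With $p=u_\xi=u_t+u_x$ and
$q=u_\eta=u_t-u_x$, the equation becomes
$$p_\eta=q_\xi=f(u).$$
Where $u>a$ and $p,q>0$, define
$$
\alpha=\log\frac pV,\quad\beta=\log\frac Vq,\quad\Theta=\alpha+\beta=\log\frac pq,
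\quad y=\Theta_\xi,\quad z=-\Theta_\eta .
$$
Then $P=-\tanh(\Theta/2)$ and $Z=e^{\alpha-\beta}-1$. We have
\begin{equation}\label{logV}
(\log V)_\eta=\frac{fq}{V^2}\ge0,\qquad(\log V)_\xi=\frac{fp}{V^2}\ge0,
\end{equation}
and hence
\begin{equation}\label{ab}
\alpha_\eta=(\log V)_\eta\,(e^{\beta-\alpha}-1),\qquad
\beta_\xi=(\log V)_\xi\,(1-e^{\beta-\alpha}).
\end{equation}
Also $y=p_\xi/p-f/q$ and $z=q_\eta/q-f/p$. When these expressions are differentiated, the
terms containing $f'$ cancel, and we find
\begin{equation}\label{yz}
y_\eta=f\Big(\frac zq-\frac yp\Big),\qquad z_\xi=f\Big(\frac yp-\frac zq\Big).
\end{equation}
This is legitimate for $u\in C^2$, since $p_\eta=q_\xi=f(u)$ is $C^1$. The $x$-derivative
along level curves is $(q\partial_\xi-p\partial_\eta)/(p+q)$. So, in the variables
$(x,\sigma)$,
\begin{equation}\label{tangent}
\alpha_x=\frac{q}{p+q}\,y,\qquad\beta_x=\frac{p}{p+q}\,z .
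\end{equation}

We shall use the standard comparison principle for cooperative systems.

\begin{lem}\label{lem comp}
Let $A,B$ be continuous on a compact set $\cR$. Suppose that every point of $\cR$ is joined
in $\cR$ by a downward vertical segment to a point where $A\ge0$, and by a leftward
horizontal segment to a point where $B\ge0$. Suppose that, along these segments,
$$A_\eta\ge a_1A+a_2B,\qquad B_\xi\ge a_3A+a_4B,$$
where the $a_i$ are bounded and $a_2,a_3\ge0$. Then $A,B\ge0$ in $\cR$.
\end{lem}
\proof{} Add $\eps e^{L(\xi+\eta)}$ to $A$ and to $B$, with $L>2\max_i\sup|a_i|$. All the
assumed inequalities become strict, apart from those on the $a_i$. If $\min(A,B)\le0$
somewhere, choose such a point with $\xi+\eta$ minimal, and say that $A\le0$ there. The
vertical segment is not reduced to a point, and $A,B>0$ on the rest of it. So $A=0$,
$B\ge0$ and $A_\eta\le0$ at the chosen point, a contradiction. Now let $\eps\to0$.\qed

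\begin{lem}\label{lem max}
Let $u$ be a solution with $u>a$ and $p,q>0$ on a compact set $\cR$. Suppose that both
backward characteristics from any point of $\cR$ stay in $\cR$ until they meet a set
$\Sigma\subset\cR$.
\begin{enumerate}
\item[(i)] If the inequalities
\begin{equation}\label{Lambda}
V/\Lambda\le p,\,q\le\Lambda V
\end{equation}
hold on $\Sigma$, they hold in $\cR$.
\item[(ii)] If $y,z\ge0$ on $\Sigma$, then $y,z\ge0$ in $\cR$.
\item[(iii)] Suppose that \eqref{Lambda} holds in $\cR$ and that $|\Theta-\Theta_0|\le\eps$
there, for a constant $\Theta_0$. Let $\nu\ge\Lambda^2(e^\eps-1)$. Then $|y|+|z|\le CV^\nu$
in $\cR$, where $C$ depends only on $\Theta_0$ and on $\sup_\Sigma(|y|+|z|)V^{-\nu}$.
\end{enumerate}
\end{lem}
\proof{} By \eqref{ab}, $\alpha_\eta=k_1(\beta-\alpha)$ and $\beta_\xi=k_2(\alpha-\beta)$, with
bounded $k_1,k_2\ge0$. For (i), apply Lemma \ref{lem comp} to
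$(\log\Lambda\pm\alpha,\log\Lambda\pm\beta)$. For (ii), apply it to \eqref{yz}. For (iii), the
functions $\hat y=e^{-\Theta_0/2}y$ and $\hat z=e^{\Theta_0/2}z$ solve
$$
\hat y_\eta=\frac fp\big(e^{\Theta-\Theta_0}\hat z-\hat y\big),\qquad
\hat z_\xi=\frac fq\big(e^{\Theta_0-\Theta}\hat y-\hat z\big).
$$
By \eqref{logV}, $(V^\nu)_\eta\ge\nu\Lambda^{-2}(f/p)V^\nu\ge(e^\eps-1)(f/p)V^\nu$, and likewise in
$\xi$. So Lemma \ref{lem comp} applies to $(CV^\nu\pm\hat y,CV^\nu\pm\hat z)$.\qed

Recall that $u$ is unbounded in every cone $K(x_0)$. Indeed, otherwise we could truncate $f$
outside a large interval. The truncated equation has a global solution, which would continue
$u$ past $(x_0,T(x_0))$.

\proof{ of Theorem \ref{thm rate}} Place the origin of the coordinates $(\xi,\eta)$ at
$(x_0,T(x_0))$, and write $Q_\delta=[-\delta,0]^2\setminus\{(0,0)\}$. In Steps 1--3, we make the
additional assumption that the closure of $K(x_0)$, with its vertex removed, is contained in
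$D$. It is removed in Step 4.

\step{Step 1: $u\to+\infty$ at the origin, in $Q_\delta$.}
This is the monotonicity argument used for $e^u$ in \cite{godin,amz}. As $u$ is bounded from
below in $Q_\delta$, so is $f(u)$. Integrating $p_\eta=q_\xi=f(u)$ from the bottom and left sides,
we get
$$p,q\ge-C_*\quad\text{in }Q_\delta$$
for some $C_*>0$. There are points $(\xi_n,\eta_n)\to(0,0)$ with $\xi_n,\eta_n<0$ and
$u(\xi_n,\eta_n)\to+\infty$. On $Q_\delta\cap\{\xi\ge\xi_n,\ \eta\ge\eta_n\}$ we have
$u\ge u(\xi_n,\eta_n)-2C_*\delta$, which proves the claim. After decreasing $\delta$, we may
assume that $u>\max(a,1)$ and $F(u)\le Cuf(u)$ in $Q_\delta$.

\step{Step 2: $p(0,\eta)\to+\infty$ as $\eta\uparrow0$, and $q(\xi,0)\to+\infty$ as
$\xi\uparrow0$.}
By symmetry, it suffices to consider $p$. Let $\phi(\eta)=u(0,\eta)$. The function
$p(0,\cdot)$ is nondecreasing, with derivative $f(\phi)$. If it is bounded, then
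$f(\phi)\in L^1(-\delta,0)$.

Since $f\ge0$ and $p\ge-C_*$, we have the pointwise inequality
$$f\le fp+(1+C_*)f\,\mathbf 1_{\{p\le1\}}.$$
Integrate it in $\xi$, using $fp=F(u)_\xi$ and $f=q_\xi$. This gives
$$
\phi'(\eta)\le C+F(\phi(\eta))+(1+C_*)k(\eta),\qquad
k(\eta)=\int_{-\delta}^0f\,\mathbf 1_{\{p\le1\}}\,d\xi .
$$
The function $k$ is integrable. Indeed, $f=p_\eta\ge0$ and $p\ge-C_*$, so
$$
\int_{-\delta}^0k\,d\eta=\int_{-\delta}^0\int_{-\delta}^0
p_\eta\mathbf 1_{\{p\le1\}}\,d\eta\,d\xi\le(1+C_*)\delta .
$$
As $\phi\ge1$ and $F(\phi)\le C\phi f(\phi)$, we obtain
$(\log\phi)'\le C(1+f(\phi)+k)\in L^1(-\delta,0)$. So $\phi$ is bounded, which contradicts
Step 1.

\step{Step 3: estimates in a full neighborhood.}
By Step 2, $p(0,\eta_1)>0$ for some $\eta_1\in(-\delta,0)$. Hence $p(\xi,\eta_1)>0$ for small
$|\xi|$. Since $p_\eta\ge0$, we get $p>0$ in $Q_\delta$ after decreasing $\delta$. The same holds
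for $q$. By continuity, there is $\delta'>0$ such that
$$\Sigma=\big([-\delta,\delta']\times\{-\delta\}\big)\cup
\big(\{-\delta\}\times[-\delta,\delta']\big)$$
is contained in $D$, with $u>a$ and $p,q>0$ on $\Sigma$.

Let $\cR=[-\delta,\delta']^2\cap D$. If $(\xi,\eta)\in\cR$, then
$[-\delta,\xi]\times[-\delta,\eta]\subset\cR$. As long as $u>a$, $p$ is nondecreasing in $\eta$
and $q$ is nondecreasing in $\xi$, so both stay positive and $u$ increases. Hence $u>a$ and
$p,q>0$ in all of $\cR$. By Lemma \ref{lem max}(i), \eqref{Lambda} holds in $\cR$ for some
$\Lambda$. In terms of $\tau=\psi(u)$, this reads
\begin{equation}\label{tau}
\Lambda^{-1}\le-\tau_\xi,\,-\tau_\eta\le\Lambda\qquad\text{in }\cR .
\end{equation}
Two points of $\cR$ can be joined in $\cR$ through their coordinatewise minimum. So $\tau$ is
Lipschitz, and it extends to the closure of $\cR$.

Let $(\xi',\eta')\in(-\delta,\delta')^2$ lie on the blow-up curve. The part of its backward cone
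outside $[-\delta,\delta']^2$ is covered by the closed backward cones of $(-\delta,\eta')$ and
$(\xi',-\delta)$, on which $u$ is bounded. So $u$ is unbounded on
$[-\delta,\xi')\times[-\delta,\eta')$. By monotonicity, $\tau(\xi',\eta')=0$.

Now $\tau_t=(\tau_\xi+\tau_\eta)/2$, so \eqref{rate} follows from \eqref{tau}. The level curves
of $u$ have slope at most $(\Lambda^2-1)/(\Lambda^2+1)<1$ in absolute value. Near $x_0$ they
converge to the graph of $T$, which therefore obeys the same bound.

\step{Step 4: the general case.}
Suppose that the additional assumption fails. Then one of the two backward light rays from
$(x_0,T(x_0))$ meets the blow-up curve again. Since $T$ is $1$-Lipschitz, the intersection is a
nontrivial segment. Let $(x_1,T(x_1))$ be its earliest point. One of the backward rays from this
point lies in $D$ by the choice of $x_1$. The other one lies in $K(x_0)\subset D$. Also
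$K(x_1)\subset K(x_0)$. So Steps 1--3 apply at $x_1$, and $T$ has Lipschitz constant less than $1$
near $x_1$. This is impossible at the end of a segment of slope $\pm1$.\qed

\section{Regularity of the blow-up curve}\label{sec reg}
This section contains the proof of Theorem \ref{thm reg}. Let $W(r)=V(\psi^{-1}(r))$ be the value
of $V$ on the level $\tau=r$. It is continuous and nonincreasing. It is not integrable at $0$,
because $W=-(\psi^{-1})'$. Although $W$ may behave very irregularly, \eqref{super} provides enough
good levels.

\begin{lem}\label{lem levels}
Assume \eqref{super}.
\begin{enumerate}
\item[(i)] There are $n\ge1$ and $r_j\to0$ such that $W(r_j)\le r_j^{-n}$.
\item[(ii)] Let $K\ge2$ be a power of $2$ and let $C_K=K^{n+3/2}$. There are arbitrarily small $r$
such that
\begin{equation}\label{good}
W(r/2)\ge\sqrt2\,W(r)\qquad\text{and}\qquad W(r/K)\le C_KW(r).
\end{equation}
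\end{enumerate}
\end{lem}
The lemma is proved at the end of the section.

\proof{ of Theorem \ref{thm reg}} We keep the notation of Step 3 above. In $Q=Q_\delta$,
\begin{equation}\label{tauQ}
\Lambda^{-1}(|\xi|+|\eta|)\le\tau\le\Lambda(|\xi|+|\eta|).
\end{equation}
For $r<\delta/\Lambda$, the set $\Gamma_r=Q\cap\{\tau=r\}$ is a decreasing arc that joins the top side
$\eta=0$ to the right side $\xi=0$.

\step{Step 1: $\Theta$ has a limit at the origin, in $Q$.}
Let $(\bar y,\bar z)$ solve the linear system \eqref{yz} in $Q$, with $\bar y=|y|$ on the bottom side
and $\bar z=|z|$ on the left side. This is a Volterra system with continuous coefficients, which is
solved by successive approximations. By Lemma \ref{lem comp}, $|y|\le\bar y$ and $|z|\le\bar z$.

As for the telegraph process \cite{kac}, one may view $\bar y$ and $\bar z$ as densities of particles
that travel along the two families of characteristics and switch from one to the other. We show that
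almost all of them leave $Q$ before reaching the origin. Set
$$\mathcal M(r)=\int_{\Gamma_r}\big(\bar y\,|d\xi|+\bar z\,|d\eta|\big).$$
Since $\bar y_\eta+\bar z_\xi=0$, we have, for $r'<r$,
\begin{equation}\label{flux}
\mathcal M(r)-\mathcal M(r')=\int_{\{\eta=0,\ r'\le\tau\le r\}}\bar y\,d\xi
+\int_{\{\xi=0,\ r'\le\tau\le r\}}\bar z\,d\eta\ \ge0 .
\end{equation}
Moreover,
\begin{equation}\label{monot}
(p\bar y)_\eta=\frac{fp}q\,\bar z\ge0,\qquad(q\bar z)_\xi=\frac{fq}p\,\bar y\ge0 .
\end{equation}

Fix a power of two $K\ge4\Lambda^2$, and take a small $r$ satisfying \eqref{good}. On
$\mathcal A=Q\cap\{r/K\le\tau\le r\}$, the ratio of any two values of $p$, or of $q$, is at least
$\kappa=(\Lambda^2C_K)^{-1}$. Let $\bar y_r(\xi)$ be the value of $\bar y$ at the point of $\Gamma_r$ with
abscissa $\xi$. By \eqref{monot},
\begin{equation}\label{lower}
\bar y(\xi,\eta)\ge\kappa\,\bar y_r(\xi)\qquad\text{in }\mathcal A .
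\end{equation}

First consider the points of $\Gamma_r$ with $\xi\le-r/(4\Lambda)$. By \eqref{tauQ},
$\tau(\xi,0)\ge r/K$, so $(\xi,0)\in\mathcal A$. Then \eqref{flux} and \eqref{lower} give
$$
\kappa\int_{\{\xi\le-r/(4\Lambda)\}}\bar y_r\,d\xi\le\mathcal M(r)-\mathcal M(r/K).
$$

For the remaining points, consider
$$\mathcal S=Q\cap\{\xi\ge-r/(4\Lambda),\ r/2\le\tau\le r\}.$$
By \eqref{tau}, a horizontal segment from a point of $\mathcal S$ to the right side stays in
$\{r/4\le\tau\le r\}\subset\mathcal A$. Integrating the second identity of \eqref{monot} along these
segments, we get
$$
\bar z(0,\eta)\ge\kappa\int_{\{\xi\,:\,(\xi,\eta)\in\mathcal S\}}\frac fp\,\bar y\,d\xi .
$$
If $-r/(4\Lambda)\le\xi\le0$, then $\tau\le r/4$ at $(\xi,0)$. So the vertical slice of $\mathcal S$ at
$\xi$ runs from $\Gamma_r$ to $\Gamma_{r/2}$. On this slice, \eqref{logV} and \eqref{good} give
$$
\int\frac fp\,d\eta=\int\frac{V^2}{pq}(\log V)_\eta\,d\eta\ge\frac{\log\sqrt2}{\Lambda^2}.
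$$
By \eqref{flux}, \eqref{lower} and Fubini's theorem,
$$
\frac{\kappa^2\log\sqrt2}{\Lambda^2}\int_{\{\xi\ge-r/(4\Lambda)\}}\bar y_r\,d\xi
\le\mathcal M(r)-\mathcal M(r/K).
$$

The same estimates hold for $\bar z$, after exchanging $\xi$ and $\eta$. Altogether,
$\mathcal M(r)\le C(\mathcal M(r)-\mathcal M(r/K))$ for arbitrarily small $r$, with $C$ independent of $r$.
Since $\mathcal M$ is monotone, it follows that $\mathcal M(r)\to0$ as $r\to0$.

A point of $\Gamma_{r'}$, $r'\le r$, can be joined to the right endpoint of $\Gamma_r$ by following
$\Gamma_{r'}$ and then the right side. We have $d\Theta=y\,d\xi-z\,d\eta$. So, by \eqref{flux}, the variation
of $\Theta$ along this path is at most $\mathcal M(r)$. Hence $\Theta$ has a limit $\Theta_0$ at the origin.

\step{Step 2: $y$ and $z$ are bounded near the origin, in $D$.}
By Step 1, Lemma \ref{lem max}(iii) applies with $\nu=1/(2n)$ and $\Sigma=\Gamma_{r_*}$, if $r_*$ is small.
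So $|y|+|z|\le CV^{1/(2n)}$ in $Q\cap\{\tau\le r_*\}$. By Lemma \ref{lem levels}(i),
$|y|+|z|\le Cr_j^{-1/2}$ on $\Gamma_{r_j}$. We may therefore fix $r<\delta/\Lambda$ such that
\begin{equation}\label{small}
\max(|y|,|z|)<\frac1{4\Lambda^3r}
\end{equation}
on $\Gamma_r$. For small $\delta''\in(0,\delta')$, \eqref{small} still holds on
$\Gamma'=\cR\cap[-\delta,\delta'']^2\cap\{\tau=r\}$, and $\tau>r$ on the bottom and left sides of
$[-\delta,\delta'']^2$. Backward characteristics from
$$\cR'=\cR\cap[-\delta,\delta'']^2\cap\{\tau\le r\}$$
then stay in $\cR'$ until they meet $\Gamma'$.

By \eqref{yz}, the functions $y^*=e^{-\Theta/2}y$ and $z^*=e^{\Theta/2}z$ satisfy
$$
y^*_\eta=\frac fp(z^*-y^*)+\frac z2\,y^*,\qquad z^*_\xi=\frac fq(y^*-z^*)+\frac y2\,z^* .
$$
Note that $e^{|\Theta|/2}\le\Lambda$. Suppose that $|y|,|z|\le1/(\Lambda r)$ on the compact set
$\cR'\cap\{\tau\ge r'\}$, for some $r'\in(0,r]$. The function
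$$H=\frac1{4\Lambda^2r}\exp\frac{r-\tau}{2r}$$
satisfies $H_\xi,H_\eta\ge H/(2\Lambda r)$ by \eqref{tau}. On $\Gamma'$, $H\ge|y^*|,|z^*|$ by \eqref{small}.
Lemma \ref{lem comp}, applied to $(H\pm y^*,H\pm z^*)$, gives
$$
|y|,|z|\le\Lambda H\le\frac{\sqrt e}{4\Lambda r}<\frac1{2\Lambda r}
\qquad\text{on }\cR'\cap\{\tau\ge r'\}.
$$
By continuity in $r'$, this bound holds in all of $\cR'$.

\step{Step 3: conclusion.}
In the variables $(x,\sigma)$, $\cR'$ contains a set $B\times[\sigma_0,0)$, where $B$ is an interval centered
at $x_0$. On this set, $U$ stays in a compact subset of $\cO$ by \eqref{Lambda}, and $U_x$ is bounded by Step 2
and \eqref{tangent}. Lemma \ref{lem asym} gives $T\in C^{1,1}$ and \eqref{profile}.

If $f$ and the data are smooth, then $u$ is smooth in $D$. Choose $\varrho$ with
$[x_0-2\varrho,x_0+2\varrho]\subset B$, and increase $\sigma_0$ so that $c|\sigma_0|\le\varrho$. Lemma
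\ref{lem energy} bounds every $\partial_x^kU$ for $|x-x_0|<\varrho$ and $\sigma_0\le\sigma<0$. The second part of
Lemma \ref{lem asym} completes the proof.\qed

\proof{ of Lemma \ref{lem levels}} Put $r_j=2\psi(m_j)$. For large $j$,
$$
\frac{r_j}2W(r_j)\le\int_{r_j/2}^{r_j}W=m_j-\psi^{-1}(r_j)\le m_j\le(r_j/2)^{-1/\eps}.
$$
This gives (i) for any $n>1+1/\eps$.

If $W(r/K)>K^{n+1}W(r)$ held for all small $r$, then $r^{n+1}W(r)$ would be bounded away from $0$ near $0$,
contrary to (i). So there are arbitrarily small $r'$ with $W(r'/K)\le K^{n+1}W(r')$. Similarly, the set
$$E=\{r:W(r/2)\ge\sqrt2\,W(r)\}$$
accumulates at $0$. Otherwise we would have $W(r)\le Cr^{-1/2}$, and $W$ would be integrable at $0$.

Given such an $r'$, let $r$ be the smallest element of $E$ with $r\ge r'$. Then $r\to0$ as $r'\to0$. If $r=r'$,
we are done. If $r>r'$, then $W(r''/2)\le\sqrt2\,W(r'')$ for all $r''\in[r',r]$. Halve $r$ repeatedly, until we
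either reach $r/K$ or fall below $r'$. In the first case, $W(r/K)\le\sqrt K\,W(r)$. In the second,
$W(r')\le\sqrt K\,W(r)$, so
$$W(r/K)\le W(r'/K)\le K^{n+3/2}W(r).$$
In both cases \eqref{good} holds.\qed

\section{Corners for slowly growing nonlinearities}\label{sec corner}
If $Z$ is neglected in \eqref{cons}, then $P$ solves the conservation law $P_\sigma=(\sqrt{1-P^2})_x$, whose
solutions form shocks. We show that, under \eqref{slow}, $Z$ is too small to smooth out a shock before
$\sigma=0$.

\proof{ of Theorem \ref{thm corner}} View $\Phi=G/F$ as a function of $\sigma$. Condition \eqref{slow} says that
$\Phi/\sigma^2$ is integrable at $0$. Fix $\sigma_0=-r_0<0$ such that
\begin{equation}\label{choice}
2^{11}\int_{\sigma_0}^0\frac{\Phi}{\sigma^2}\,d\sigma\le\frac14 .
\end{equation}
Let $w_0$ be smooth, odd and nondecreasing, with $w_0=1/2$ for $x\ge r_0/16$. We solve \eqref{sys} from
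$\sigma_0$, with $h_0=-\int_0^xw_0$, $P=-w_0$ and $Z=0$. Write $w=-P$. By uniqueness, $w$ is odd and $Z$ is even
in $x$.

\step{Step 1: the solution exists up to $\sigma=0$.}
Initially, $\alpha=\beta=\operatorname{artanh}w_0$. So \eqref{Lambda} holds there with $\Lambda=\sqrt3$ and, by
\eqref{tangent}, $y$ and $z$ are nonnegative and bounded. Apply Lemma \ref{lem max} to the associated solution
$u$, on backward cones cut by the initial curve. As long as $U$ exists, \eqref{Lambda} holds, $y,z\ge0$, and
$y+z\le CV^\nu$ for some fixed $C$ and $\nu$. By \eqref{tangent} and the continuation criterion, $U$ exists on
$\R\times[\sigma_0,0)$.

Furthermore, $\alpha$, $\beta$ and $w=\tanh((\alpha+\beta)/2)$ are nondecreasing in $x$, and $|w|\le1/2$. The
constant $(P,Z)=(-1/2,0)$ solves \eqref{sys}. So, by finite speed of propagation, $w=1/2$ for all $x$ larger than
some fixed number.

\step{Step 2: an approximate conservation law.}
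We have $-2\rho\gamma P=(p-q)/V=e^\alpha-e^{-\beta}$. This function is odd and nondecreasing in $x$, and it is
bounded by $2/\sqrt3$. By \eqref{cons},
$$(FZ)_\sigma=F\,(e^\alpha-e^{-\beta})_x\ge0 .$$
Hence $Z\ge0$. Since $F\,d\sigma=\frac12V\,du$, we also get
$$
\int_0^{+\infty}Z\,dx\le\frac2{\sqrt3\,F}\int_{\sigma_0}^\sigma F\,d\sigma'\le\Phi .
$$
Put $d=\sqrt{1-w^2}\,(1-1/\rho)$, so that $0\le d\le Z$. Then \eqref{cons} gives
\begin{equation}\label{law}
w_\sigma+\big(\sqrt{1-w^2}-d\big)_x=0,\qquad d\ge0,\qquad\int_0^{+\infty}d\,dx\le\Phi .
\end{equation}

\step{Step 3: from one scale to the next.}
Let $r\le r_0$ and $k\in[1/4,1/2]$. We claim that
\begin{equation}\label{scale}
w\Big(\frac r{16},-r\Big)\ge k\quad\Longrightarrow\quad
w\Big(\frac r{32},-\frac r2\Big)\ge k-2^{11}\int_{-r}^{-r/2}\frac\Phi{\sigma^2}\,d\sigma .
\end{equation}
We use an entropy of Kruzhkov's type \cite{kruzhkov}. For $-r\le\sigma\le-r/2$, set
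$$
\ell(\sigma)=\frac r{16}-\frac{\sigma+r}8\ge0,\qquad
I(\sigma)=\int_\ell^{+\infty}(k-w)_+\,(x-\ell)\,dx .
$$
The function $I$ is Lipschitz, and $I(-r)=0$ by assumption. The set $\{x>\ell:w<k\}$ is either empty or a bounded
interval $(\ell,X)$ with $w(X,\sigma)=k$. On this interval $0\le w<k$, so
$$
J:=\sqrt{1-w^2}-\sqrt{1-k^2}\ge\frac{(k-w)(k+w)}2\ge\frac{k-w}8 .
$$
By \eqref{law}, $(k-w)_\sigma=(J-d)_x$. Integrating by parts, we find for a.e. $\sigma$
\begin{align*}
I'&=\int_\ell^X(J-d)_x\,(x-\ell)\,dx+\frac18\int_\ell^X(k-w)\,dx\\
&=-d(X,\sigma)(X-\ell)-\int_\ell^X\Big(J-\frac{k-w}8\Big)dx+\int_\ell^Xd\,dx\ \le\ \Phi .
\end{align*}
When the set is empty, $I'=0$ a.e. So $I(-r/2)\le\int_{-r}^{-r/2}\Phi\,d\sigma$. On the other hand,
$\ell(-r/2)=0$ and $w$ is nondecreasing in $x$, so
$$I(-r/2)\ge2^{-11}r^2\,\big(k-w(r/32,-r/2)\big).$$
Since $\sigma^2\le r^2$ on $[-r,-r/2]$, this proves \eqref{scale}.

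\step{Step 4: conclusion.}
Let $r_i=2^{-i}r_0$. By \eqref{choice}, \eqref{scale} and induction, $w(x,-r_i)\ge1/4$ for all $i$ and all
$x\ge r_i/16$. Recall that $h$ is even in $x$ and that $h_x=-w$. Hence
$$
\tfrac14\big(|x|-r_i/16\big)\le h(0,-r_i)-h(x,-r_i)\le\tfrac12|x| .
$$
As $0<h_\sigma\le1$, $h$ has a finite limit $T$ as $\sigma\uparrow0$. The solution $u$ tends to $+\infty$ on the
graph of $T$, and $T$ satisfies \eqref{corner}.

It remains to move the data to a horizontal line. Take $0<\delta<T(0)-h_0(0)$. The segment
$\{t=T(0)-\delta,\ |x|\le3\delta/2\}$ lies strictly between the graphs of $h_0$ and $T$. Its domain of determinacy
contains a neighborhood of $(0,T(0))$. Choose smooth, compactly supported data that agree with $(u,u_t)$ on this
segment, and translate time. The blow-up curve of the resulting solution satisfies \eqref{corner} near $0$.

Finally, let $f(u)=u\log^\lambda(2+u^2)$ with $\lambda>2$, and write $L=\log u$. Up to constant factors, as
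$u\to+\infty$,
$$F\sim u^2L^\lambda,\qquad G\sim u^2L^{\lambda/2},\qquad\psi\sim L^{1-\lambda/2}.$$
So \eqref{KO} holds, and the integrand in \eqref{slow} is of order $1/(uL^2)$, which is integrable.\qed

\end{document}
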